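\documentclass[preprint,10pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\begin{frontmatter}

\title{Hilbert functions of local complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hilbert function of a Noetherian local ring $(R,M)$ assigns to $i$ the least number $\mu(M^i)$ of generators of $M^i$. If $R$ is a one-dimensional Cohen-Macaulay ring of multiplicity $e$, this function is bounded by $e$ and is constant from the moment it reaches $e$. It has been asked whether it must be nondecreasing when $R$ is a complete intersection.

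We show that it need not be, and that on a large scale the bound by $e$ is the only restriction: every continuous function $[0,1]\to[0,1]$ is uniformly approximated by a segment of the sequence $\mu(M^i)/e$, for a suitable complete intersection numerical semigroup ring. Up to a scalar, the same holds for complete intersections of any prescribed dimension. In particular, for each $d\geq 2$ there are normal $d$-dimensional complete intersections whose Hilbert functions fall by an arbitrarily large factor, arbitrarily many times.
\end{abstract}

\end{frontmatter}

\section{Introduction}

The numbers of generators of the powers of the maximal ideal have been central to the theory of one-dimensional local rings since the work of Lipman \cite{Lipman}, Matlis \cite{Matlis} and Sally \cite{Sbook}. Let $(R,M)$ be a one-dimensional Cohen-Macaulay local ring of multiplicity $e$. Then $\mu(M^i)\leq e$ for all $i$, and if equality holds for one $i$ it holds for every larger $i$. For a stable ring it holds already at $i=1$. Information also passes from high powers to low ones. Building on Sally \cite{Sally}, Olberding \cite[Theorem 5.6]{Olb} shows that a single two-generated power $M^n$, $n\geq 2$, forces $e\leq 2$, so that every power is two-generated. One would like to know how generally a high power with few generators controls the lower powers, and above all when the {\it Hilbert function} $i\mapsto\mu(M^i)$ is nondecreasing.

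The first decreasing examples are due to Herzog and Waldi \cite{HW} and Eakin and Sathaye \cite{ES}. Sally conjectured that there are none of small embedding dimension. Elias \cite{Elias} proved this for equicharacteristic rings of embedding dimension three, while Orecchia \cite{Or} and Gupta and Roberts \cite{GR} found examples in all larger embedding dimensions. Attention then turned to Gorenstein rings and complete intersections; see Rossi's survey \cite{Rossi}. Oneto, Strazzanti and Tamone \cite{OST} settled the Gorenstein case by constructing symmetric numerical semigroups with decreasing Hilbert function. Theirs is the earlier work closest to ours. For complete intersections there are positive results. Puthenpurakal \cite{Put} proved monotonicity in codimension two and any positive dimension, and Arslan, Mete and \c{S}ahin \cite{AMS} proved it for large families of monomial curves obtained by gluing. As far as we know, the question has remained open for complete intersections, even for monomial curves.

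In this article we answer the question negatively, and we show that no restriction on the large-scale shape of the Hilbert function can take the place of monotonicity, in any dimension.

\medskip

{\noindent}{\bf Theorem 5.1.} {\it Let $k$ be a field, let $d\geq 0$, let $\varphi:[0,1]\to[0,1]$ be continuous, and let $\varepsilon>0$. There exist a $d$-dimensional complete intersection $(R,M)$ over $k$, a real number $c>0$, and integers $a\geq 0$ and $n\geq 1/\varepsilon$ such that
$$\left|\frac{\mu(M^{a+i})}{c}-\varphi\Big(\frac in\Big)\right|<\varepsilon\qquad\text{for } i=0,1,\ldots,n.$$
In addition, the following can be arranged.
\begin{itemize}
\item[{\em (1)}] If $d=1$, then $R$ is a numerical semigroup ring and $c$ is its multiplicity.
\item[{\em (2)}] If $d\geq 2$ and $k$ is infinite, then $R$ is a normal domain with an isolated singularity.
\end{itemize}}

Thus a power of $M$ in a complete intersection monomial curve can need almost $e$ generators while a later power needs fewer than $\varepsilon e$ (Corollary~\ref{dim one}). The case $d\geq 2$ does not follow from the case $d=1$ by adjoining variables, since that operation replaces the Hilbert function by its partial sums. We also give an explicit one-dimensional complete intersection of embedding dimension $11$ whose Hilbert function decreases (Example~\ref{explicit}). It can be checked by hand from Proposition~\ref{count}.

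Our rings are obtained by adjoining roots of monomials to a monomial complete intersection. In Section 3 we observe that the $M$-adic order of a monomial is then the optimal value of a packing problem. In Section 4 we choose the monomials according to a sparse graph whose vertices fall into several classes, and in which a packing can make substantial use of only one class. The best class changes with the degree of the monomial being packed, and these changes can be placed at will. Since the graph is sparse, the effect of the adjoined roots is asymptotically just a translation of the Hilbert function. The theorem is deduced in Section 5.

\smallskip

{\it Conventions.} Rings are commutative and Noetherian, and $k$ is an arbitrary field. A {\it complete intersection over $k$} is a local ring $k[[X_1,\ldots,X_p]]/(F_1,\ldots,F_q)$ of dimension $p-q$. Length is denoted by $\ell$. For a tuple $\alpha$ of nonnegative integers, $|\alpha|$ is the sum of its entries. For an integer $w\geq1$ we put $[w]=1+z+\cdots+z^{w-1}$.

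\section{Preliminaries and background}

\subsection{Hilbert functions}

For a local ring $(R,M)$ we write
$$H_R(i)=\mu(M^i),\qquad L_R(i)=\ell(R/M^i)=\sum_{j<i}H_R(j),$$
with $M^i=R$ and $L_R(i)=0$ for $i\leq 0$, and $H_R(i)=0$ for $i<0$. We say that $(R,M)$ and $(R',M')$ {\it agree to order $N$} if $R/M^N\cong R'/(M')^N$. In that case $H_R(i)=H_{R'}(i)$ for $i<N$ and $L_R(i)=L_{R'}(i)$ for $i\leq N$.

\begin{lemma}\label{average}
Let $(R,M)$ be a complete intersection over $k$, let $w,N\geq 1$, and let $g\in M^N$. Then $R'=R[u]/(u^w-g)$ is a complete intersection over $k$ of the same dimension as $R$, and
$$H_{R'}(i)=L_R(i+1)-L_R(i+1-w)\qquad\text{for } 0\leq i<N.$$
\end{lemma}

\begin{proof}
The ring $R'$ is local, is finite and free over $R$, and is presented with one more variable and one more equation. This proves the first assertion. It agrees to order $N$ with $R[u]/(u^w)$, in which the $i$th power of the maximal ideal is $\bigoplus_{j<w}M^{i-j}u^j$. Hence $H_{R'}(i)=\sum_{j=0}^{w-1}H_R(i-j)$ for $i<N$.
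\end{proof}

\subsection{Numerical semigroup rings}

A {\it numerical semigroup ring} is a ring $k[[\Gamma]]=k[[\tau^\gamma:\gamma\in\Gamma]]$, where $\Gamma$ is a submonoid of $\mathbb N$ with finite complement. We call $\gamma$ the {\it exponent} of $\tau^\gamma$. The multiplicity of $k[[\Gamma]]$ is the least positive element of $\Gamma$. The next lemma is the simplest case of the classical gluing construction; see Delorme \cite{Del}.

\begin{lemma}\label{glue}
Let $0\neq\gamma\in\Gamma$, and let $w\geq1$ be prime to $\gamma$. Then $k[[\Gamma]][u]/(u^w-\tau^\gamma)$ is the numerical semigroup ring of $w\Gamma+\gamma\mathbb N$. In this ring $u$ has exponent $\gamma$, and the exponents of the old monomials are multiplied by $w$.
\end{lemma}

\begin{proof}
Map the ring to $k[[\sigma]]$ by $\tau\mapsto\sigma^w$ and $u\mapsto\sigma^\gamma$. The image is $k[[w\Gamma+\gamma\mathbb N]]$. The map is injective, because the summands $k[[\Gamma]]u^j$, $0\leq j<w$, are sent injectively to series whose exponents lie in distinct classes modulo $w$.
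\end{proof}

\subsection{Isolated singularities}

A standard Bertini argument allows us to improve a complete intersection without changing a given initial segment of its Hilbert function.

\begin{lemma}\label{bertini}
Let $k$ be infinite, let $R$ be a complete intersection over $k$ of dimension $d\geq 1$, and let $N\geq 1$. Then $R$ agrees to order $N$ with a $d$-dimensional complete intersection $R'$ over $k$ that is regular on its punctured spectrum. The ring $R'$ is reduced, and it is a normal domain if $d\geq 2$.
\end{lemma}

\begin{proof}
Write $R=k[[X_1,\ldots,X_p]]/(F_1,\ldots,F_q)$ with $d=p-q$. We may assume $q\geq1$. Let $\mathcal P$ be the affine space of $q$-tuples $G$ of polynomials of degree at most $N+1$ with $G_j\equiv F_j$ modulo $(X)^N$. Work over the algebraic closure of $k$, and let $x\neq 0$ be a point of $\mathbb A^p$, say with $x_1\neq0$. The monomials $X_1^N,X_1^NX_1,\ldots,X_1^NX_p$ realize all $1$-jets at $x$. Therefore the tuples $G$ that vanish at $x$ and have Jacobian matrix of rank less than $q$ there form a subset of $\mathcal P$ of codimension $q+(p-q+1)=p+1$.

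The union of these subsets over all $x\neq0$ is thus not dense in $\mathcal P$, and we can choose a $k$-rational $G$ outside it. The scheme $V(G)$ is smooth of dimension $d$ away from the origin. Its completed local ring $R'$ at the origin is a complete intersection of dimension $d$, and by excellence it is regular on the punctured spectrum. The last assertion follows from Serre's criteria.
\end{proof}

\subsection{Sparse graphs}

We need graphs with a weak expansion property. The proof is the usual argument with random matchings, which goes back to Pinsker; see \cite{HLW}. A set of vertices is {\it independent} if no two of its members are adjacent.

\begin{lemma}\label{graph}
Let $s\geq 2$ and $0<\delta<1$. There is an integer $\Delta$ such that, for every $n\geq1$, there is a graph on a vertex set $V_1\sqcup\cdots\sqcup V_s$, with $|V_j|=n$, having these properties.
\begin{itemize}
\item[{\em (1)}] Each $V_j$ is independent, and each vertex has degree between $1$ and $\Delta$.
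\item[{\em (2)}] An independent set has at least $\delta n$ members in at most one of the $V_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $D\geq1$ with $4(1-\delta)^{\delta D}<1$. Fix $i<j$, and let $S\subseteq V_i$ and $T\subseteq V_j$ each have at least $\delta n$ elements. A uniformly random perfect matching between $V_i$ and $V_j$ contains no edge from $S$ to $T$ with probability at most $(1-\delta)^{\delta n}$. There are at most $4^n$ pairs $(S,T)$, so some union of $D$ perfect matchings contains an edge from $S$ to $T$ for every such pair. Take such a union for each $i<j$, and put $\Delta=(s-1)D$.
\end{proof}

\section{Root extensions}

We now introduce the rings from which all of our examples are derived.

\begin{notation}\label{roots}
Let $d,r\geq 1$ and $\kappa\geq 2$, and put
$$A=k[[t_1,\ldots,t_d,y_1,\ldots,y_r]]/(y_1^\kappa,\ldots,y_r^\kappa).$$
Let $(f_b)_{b\in B}$ be a finite family of nonzero monomials of $A$, each divisible by some $y_i$, and let $w_b>\deg f_b$ be integers. The associated {\it root extension} is
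$$R=A[u_b:b\in B]/(u_b^{w_b}-f_b:b\in B).$$
We call $w_b-\deg f_b$ the {\it gain} of $b$, and we put $\mathcal B=\prod_{b\in B}\{0,1,\ldots,w_b-1\}$.

A {\it packing} of a nonzero monomial $x\in A$ is a tuple $(c_b)\in\mathbb N^B$ such that $\prod_b f_b^{c_b}$ divides $x$ as a monomial. Its gain is $\sum_b c_b(w_b-\deg f_b)$. Finally,
$$\nu(x)=\deg x+(\text{largest gain of a packing of }x).$$
\end{notation}

\begin{proposition}\label{count}
With Notation~\ref{roots}, $R$ is a complete intersection over $k$ of dimension $d$ and multiplicity $\kappa^r\prod_b w_b$. Moreover,
$$L_R(i)=\#\{(x,\beta):\ \nu(x)+|\beta|<i\},$$
where $x$ ranges over the nonzero monomials of $A$ and $\beta$ over $\mathcal B$. Equivalently,
$$\sum_i H_R(i)z^i=\prod_{b\in B}[w_b]\cdot\sum_x z^{\nu(x)}.$$
\end{proposition}

\begin{proof}
The ring $R$ has $d+r+|B|$ variables and $r+|B|$ equations, and it is free of rank $\kappa^r\prod w_b$ over $k[[t_1,\ldots,t_d]]$. The $y_i$ and $u_b$ are nilpotent, so $R$ is local and $(t_1,\ldots,t_d)$ is a reduction of its maximal ideal $M$. The first assertion follows.

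To compute $R/M^i$ we may replace power series by polynomials. The elements $xu^\beta$ then form a $k$-basis of $R$, and $M^i$ is spanned by the images of the monomials in $t,y,u$ of degree at least $i$. Write such a monomial as $x'\prod_b u_b^{c_bw_b+\beta_b}$, with $\beta\in\mathcal B$ and $x'$ a monomial in $t,y$. Its image is either zero or the basis element $xu^\beta$, where $x=x'\prod_b f_b^{c_b}$. Its degree is $\deg x+\sum_b c_b(w_b-\deg f_b)+|\beta|$. Every packing of $x$ occurs in this way, so $M^i$ is spanned by the basis elements with $\nu(x)+|\beta|\geq i$.
\end{proof}

Root extensions are not reduced. In dimension one, however, an arithmetic condition on the $w_b$ lets us replace them by semigroup rings. If $d=1$, $\kappa=2$ and $f=t_1^h\prod_{i\in Z}y_i$, define
$$\gamma(f)=2^rh+\sum_{i\in Z}2^{r-i}.$$

\begin{proposition}\label{semigroup}
With Notation~\ref{roots}, let $d=1$ and $\kappa=2$. Suppose the $w_b$ are distinct primes and $w_b\nmid\gamma(f_b)$ for all $b$. Then, for each $N_0$, there is a complete intersection numerical semigroup ring that agrees with $R$ to order $N_0$ and has the same multiplicity as $R$.
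\end{proposition}

\begin{proof}
Let $N\geq N_0$ be a positive multiple of $2\prod_b w_b$, and write $t=t_1=y_0$. Define $R'$ by the equations
$$y_i^2=t^Ny_{i-1}\quad(1\leq i\leq r),\qquad u_b^{w_b}=f_b\quad(b\in B).$$
Then $R'$ is a complete intersection that agrees with $R$ to order $N$. We build it from $k[[t]]$ by repeated use of Lemma~\ref{glue}.

Put $\gamma_0=1$ and $\gamma_i=2^{i-1}N+\gamma_{i-1}$, so that $\gamma_i\equiv1\pmod N$. After $y_1,\ldots,y_{i-1}$ have been adjoined, $t^Ny_{i-1}$ has the odd exponent $\gamma_i$, and so the lemma applies to $y_i$. After all the $y_i$ have been adjoined, $t$ has exponent $2^r$ and $y_i$ has exponent $2^{r-i}\gamma_i\geq 2^{r-1}N$. The exponent of $f_b$ is now congruent to $\gamma(f_b)$ modulo $N$, hence is prime to $w_b$. It remains so after multiplication by the other primes $w_{b'}$. Thus the lemma applies to each $u_b$ in turn.

In $R'$ the exponent of $t$ is $e=2^r\prod w_b$. Each $y_i$, and hence each $f_b$, has exponent at least $eN/2$. So $u_b$ has exponent at least $eN/(2w_b)\geq e$, and $R'$ has multiplicity $e$.
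\end{proof}

Proposition~\ref{count} already suffices to disprove monotonicity.

\begin{example}\label{explicit}
{\it A one-dimensional complete intersection of embedding dimension $11$ whose Hilbert function decreases.} Let $q\geq 28$, and let $R$ be the quotient of $k[[t,y_1,y_2,u_1,\ldots,u_8]]$ by the ten elements
\begin{gather*}
y_1^3,\qquad y_2^3,\qquad u_1^3-y_1^2,\qquad u_2^3-y_1y_2,\qquad u_3^3-y_2^2,\\
u_4^5-y_1^2y_2,\qquad u_5^5-y_1y_2^2,\qquad u_6^7-y_1^2y_2^2,\\
u_7^q-t^{q-2}y_1,\qquad u_8^q-t^{q-2}y_2.
\end{gather*}
For $b\leq 6$ the gain of $b$ is one less than the $y$-degree of $f_b$, and for $b=7,8$ it equals that degree. Let $y$ be a nonzero monomial in $y_1,y_2$ of degree $j\geq1$. If $j\geq 2$, then $y$ is one of $f_1,\ldots,f_6$. Consequently the largest gain of a packing of $t^hy$ is $j$ when $h\geq(q-2)j$, and is $j-1$ otherwise. As $h$ varies, $\nu(t^hy)$ therefore takes once each value $\geq 2j-1$ other than $qj-1$.

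There are $2,3,2,1$ such monomials $y$ of degrees $1,2,3,4$, respectively. Including $y=1$, we find that the Hilbert series of $R$ is
$$P(z)\,[q]^2\left(\frac{1+2z+3z^3+2z^5+z^7}{1-z}-2z^{q-1}-3z^{2q-1}-2z^{3q-1}-z^{4q-1}\right),$$
where $P=[3]^3[5]^2[7]$ is palindromic of degree $20$ and $P(1)=4725$. The fraction contributes $4725\cdot 9q^2$ to $H_R(i)$ for every $i\geq 2q+25$. For $2q-2\leq i\leq 3q-2$, the coefficient of $z^i$ in $[q]^2(2z^{q-1}+3z^{2q-1}+2z^{3q-1}+z^{4q-1})$ is
$$2(3q-2-i)+3(i-2q+2)=i+2.$$
Multiplying by $P$, we obtain
$$H_R(i)=4725\,(9q^2+8-i)\qquad\text{for } 2q+25\leq i\leq 3q-2.$$
So $H_R$ decreases strictly at $q-27$ consecutive steps. For $q=28$ we have $H_R(81)=4725\cdot6983$ and $H_R(82)=4725\cdot6982$. If $k$ is infinite, Lemma~\ref{bertini} gives a reduced complete intersection with the same embedding dimension and the same values in this range.
\end{example}

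\section{Prescribing the Hilbert-Samuel function}

The decrease in Example~\ref{explicit} is small compared with the multiplicity. To control the entire shape of $L_R$ on an interval, we use the following construction. The order in which its parameters are chosen is important.

\begin{setting}\label{setting}
Fix $d\geq1$, $s\geq2$, rational numbers $0<p_1<\cdots<p_s$ with $p_{j+1}-p_j\leq 1$, and a real number $\eta$ with $0<\eta<p_1/3$.

\smallskip

(a) {\it The target function.} Put $g_j=G+j-p_j$, where $G$ is a positive integer so large that $g_1\geq1$ and $g_1/p_1\geq\cdots\geq g_s/p_s$. Note that $g_1\leq\cdots\leq g_s$. For $\xi\geq0$ define
$$\theta(\xi)=\max_{1\leq j\leq s}\ g_j\min\{1,\xi/p_j\},\qquad \psi(\xi)=\xi+\theta(\xi).$$
The two chains of inequalities give $\theta(p_j)=g_j$. Since $\theta$ is nondecreasing,
\begin{equation}\label{psi}
\psi(p_j)=G+j,\qquad\text{and}\qquad \psi(\xi')-\psi(\xi)\geq\xi'-\xi\quad\text{for }\xi'\geq\xi.
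\end{equation}

(b) {\it The constants.} Choose $0<\delta<1$ with $\delta\,(1+(s+5)g_s)\leq\eta$. Let $\Delta$ be given by Lemma~\ref{graph}, and choose an integer $m\geq 6s\Delta/\delta$.

\smallskip

(c) {\it The base ring.} Let $n\geq d/\delta$ be an integer, and take a graph as in Lemma~\ref{graph}. To each edge $E$ attach a set $Y_E$ of $3m$ variables, these sets being disjoint. Let $y_1,\ldots,y_r$ be all these variables, and let $A$ be as in Notation~\ref{roots} with $\kappa=2$.

\smallskip

(d) {\it The monomials.} Let $B$ be the set of triples $b=(v,l,(Z_E))$, where $v$ is a vertex, $1\leq l\leq d$, and $Z_E$ is an $m$-element subset of $Y_E$ for each edge $E$ at $v$. We say that $b$ {\it lies at} $v$. Thus $|B|\leq ds\,2^{3m\Delta}n$. Let $W\geq r/\delta$ be an integer for which all $p_jW$ are integers. If $v\in V_j$, put
$$f_b=t_l^{\,p_jW}\prod_{E\ni v}\ \prod_{y_i\in Z_E}y_i.$$

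(e) {\it The exponents.} Choose distinct odd primes $w_b$ such that
\begin{equation}\label{gain}
(g_j-\delta)W\leq w_b-\deg f_b\leq g_jW\qquad\text{if $b$ lies at a vertex of $V_j$},
\end{equation}
and, when $d=1$, such that $w_b\nmid\gamma(f_b)$. For fixed $n$ this is possible once $W$ is large. Indeed, by the prime number theorem the number of primes satisfying \eqref{gain} tends to infinity with $W$. Since $0<\gamma(f_b)\leq 2^r(p_sW+1)$, at most one of them divides $\gamma(f_b)$ for large $W$.

\smallskip

For each $n$ we make one such choice of $W$ and the $w_b$. Let $R_n$ be the resulting root extension, and put
$$h=nW,\qquad e=2^r\prod_b w_b,\qquad a_0=\sum_b\frac{w_b-1}{2}.$$
\end{setting}

Below, $o(\cdot)$ and $O(\cdot)$ refer to $n\to\infty$ with the data preceding (c) held fixed. For instance, $w_b\leq(p_s+g_s+1)W$ and $|B|=O(n)$, so that $a_0=O(h)$.

The nonzero monomials of $A$ are the $t^\alpha y$, where $\alpha\in\mathbb N^d$ and $y$ is one of the $2^r$ squarefree monomials in $y_1,\ldots,y_r$.

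\begin{definition}
An edge $E$ is {\it good} for $y$ if at least $m$, but fewer than $2m$, of the variables in $Y_E$ divide $y$. The monomial $y$ is {\it typical} if all but at most $\delta n$ edges are good for $y$. A tuple $\beta\in\mathcal B$ is {\it typical} if $\big||\beta|-a_0\big|\leq\eta h$.
\end{definition}

\begin{lemma}\label{typical}
With Setting~\ref{setting}, the proportion of the $e$ pairs $(y,\beta)$ in which both entries are typical tends to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Choose $y$ and $\beta$ uniformly at random. The number of variables in $Y_E$ that divide $y$ has mean $3m/2$ and variance $3m/4$. By Chebyshev's inequality, $E$ fails to be good with probability at most $3/m$. These events are independent, and there are at most $s\Delta n$ edges. So the number of edges that are not good has mean and variance at most $\delta n/2$. Hence $y$ is typical with probability at least $1-2/(\delta n)$.

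The entries of $\beta$ are independent, so $|\beta|$ has mean $a_0$ and variance at most $\sum_b w_b^2=O(nW^2)$. Since $h^2=n^2W^2$, Chebyshev's inequality shows that $\beta$ is typical with probability $1-O(1/n)$.
\end{proof}

The next lemma is the heart of the construction. A good edge has enough variables to serve one of its endpoints, but not both.

\begin{lemma}\label{order}
With Setting~\ref{setting}, if $y$ is typical, then for all $\alpha\in\mathbb N^d$,
$$\left|\frac{\nu(t^\alpha y)}{h}-\psi\Big(\frac{|\alpha|}{h}\Big)\right|\leq\eta.$$
\end{lemma}

\begin{proof}
Put $\xi=|\alpha|/h$. We have $\deg(t^\alpha y)=\xi h+\deg y$ and $0\leq\deg y\leq r\leq\delta h$. In view of the choice of $\delta$, the lemma follows from two claims.

\smallskip

\textsc{Claim 1}. {\it Every packing of $t^\alpha y$ has gain at most $\big(\theta(\xi)+(s+5)g_s\delta\big)h$.}

\smallskip

Let $(c_b)$ be a packing, and let $c(v)$ be the sum of the $c_b$ over the $b$ lying at $v$. If $E$ is an edge with endpoints $v$ and $v'$, then $\prod f_b^{c_b}$ has degree $m(c(v)+c(v'))$ in the variables of $Y_E$. Hence $c(v)+c(v')\leq3$, and $c(v)+c(v')\leq1$ if $E$ is good.

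At most $2\delta n$ vertices lie on an edge that is not good. By \eqref{gain}, they contribute at most $6\delta n\,g_sW$ to the gain. Let $I$ be the set of the remaining vertices with $c(v)>0$. Each vertex lies on some edge, so $c(v)=1$ for $v\in I$, and $I$ is independent. By Lemma~\ref{graph}(2) there is $j$ such that $|I\setminus V_j|\leq(s-1)\delta n$. These vertices contribute at most $(s-1)\delta n\,g_sW$.

Finally, comparing degrees in the variables $t_l$ gives $|I\cap V_j|\,p_jW\leq|\alpha|$. Thus $|I\cap V_j|\leq n\min\{1,\xi/p_j\}$, and $I\cap V_j$ contributes at most $\theta(\xi)h$. Adding the three contributions proves the claim.

\smallskip

\textsc{Claim 2}. {\it Some packing of $t^\alpha y$ has gain at least $\big(\theta(\xi)-(g_s+1)\delta\big)h$.}

\smallskip

Choose $j$ with $\theta(\xi)=g_j\lambda$, where $\lambda=\min\{1,\xi/p_j\}$. If $\lambda\leq\delta$, the zero packing will do, so assume $\lambda>\delta$. Since $V_j$ is independent, at least $n-\delta n$ of its vertices lie only on good edges, and no two of them share an edge. Also, $t^\alpha$ is divisible by a product of
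$$\sum_{l=1}^d\Big\lfloor\frac{\alpha_l}{p_jW}\Big\rfloor\ \geq\ \frac{n\xi}{p_j}-d\ \geq\ n\Big(\frac{\xi}{p_j}-\delta\Big)$$
factors of the form $t_l^{p_jW}$. We can therefore match at least $n(\lambda-\delta)$ of these vertices with such factors. For each matched vertex $v$ and each edge $E$ at $v$, choose $m$ variables of $Y_E$ that divide $y$. This defines a packing, and by \eqref{gain} its gain is at least
$$(g_j-\delta)(\lambda-\delta)h\geq\big(g_j\lambda-(g_s+1)\delta\big)h.\qedhere$$
\end{proof}

\begin{theorem}\label{samuel}
Let $d\geq1$, $s\geq2$ and $\varepsilon>0$, and let $0<p_1\leq\cdots\leq p_s$ be real numbers with $p_{j+1}-p_j\leq1$. There exist a $d$-dimensional complete intersection $R$ over $k$, of multiplicity $e$ say, and positive integers $a$ and $h$ such that
$$\left|\frac{d!\,L_R(a+jh)}{e\,h^d}-p_j^d\right|<\varepsilon\qquad\text{for } j=1,\ldots,s.$$
If $d=1$, then $R$ can be chosen to be a numerical semigroup ring.
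\end{theorem}

\begin{proof}
Approximating $p_1$ by a positive rational number and each difference $p_{j+1}-p_j$ by a rational number in $(0,1]$, we may assume the $p_j$ are as in Setting~\ref{setting}. Choose $0<\eta<p_1/3$ so that $|(p_j\pm3\eta)^d-p_j^d|<\varepsilon/2$ for all $j$, and form the rings $R_n$. Put $a=a_0+Gh$, and fix $j$.

By Proposition~\ref{count}, $R_n$ has multiplicity $e$, and $L_{R_n}(a+jh)$ is the sum, over the $e$ pairs $(y,\beta)$, of the numbers
$$C(y,\beta)=\#\{\alpha\in\mathbb N^d:\ \nu(t^\alpha y)+|\beta|<a_0+(G+j)h\}.$$

Suppose first that $y$ and $\beta$ are typical. By Lemma~\ref{order}, $\nu(t^\alpha y)+|\beta|$ differs from $a_0+\psi(|\alpha|/h)h$ by at most $2\eta h$. By \eqref{psi}, every $\alpha$ with $|\alpha|\leq(p_j-3\eta)h$ is counted in $C(y,\beta)$, and no $\alpha$ with $|\alpha|\geq(p_j+3\eta)h$ is counted. Therefore, uniformly over the typical pairs,
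$$(p_j-3\eta)^d-o(1)\ \leq\ \frac{d!\,C(y,\beta)}{h^d}\ \leq\ (p_j+3\eta)^d+o(1).$$

For an arbitrary pair we have $\nu(t^\alpha y)\geq|\alpha|$. Since $a_0=O(h)$, this gives the uniform bound $C(y,\beta)=O(h^d)$. By Lemma~\ref{typical}, the pairs that are not typical contribute $o(eh^d)$ to the sum, and there are $(1-o(1))e$ typical pairs. Hence $R_n$ has the required property for all large $n$.

If $d=1$, Setting~\ref{setting}(e) allows us to apply Proposition~\ref{semigroup} to $R_n$, with $N_0=a+sh$.
\end{proof}

\section{Generators of the powers of the maximal ideal}

Theorem~\ref{samuel} controls the averages of $H_R$ over long intervals. Adjoining one more root converts these averages into individual values.

\begin{theorem}\label{main}
Let $k$ be a field, let $d\geq 0$, let $\varphi:[0,1]\to[0,1]$ be continuous, and let $\varepsilon>0$. There exist a $d$-dimensional complete intersection $(R,M)$ over $k$, a real number $c>0$, and integers $a\geq 0$ and $n\geq 1/\varepsilon$ such that
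$$\left|\frac{\mu(M^{a+i})}{c}-\varphi\Big(\frac in\Big)\right|<\varepsilon\qquad\text{for } i=0,1,\ldots,n.$$
In addition, the following can be arranged.
\begin{itemize}
\item[{\em (1)}] If $d=1$, then $R$ is a numerical semigroup ring and $c$ is its multiplicity.
\item[{\em (2)}] If $d\geq 2$ and $k$ is infinite, then $R$ is a normal domain with an isolated singularity.
\end{itemize}
\end{theorem}

\begin{proof}
Assume first that $d\geq1$. Extend $\varphi$ to $\mathbb R$ so that it is constant on $(-\infty,0]$ and on $[1,\infty)$. Choose an integer $q>\max\{1,6/\varepsilon\}$. Then choose an integer $s\geq1/\varepsilon$ such that $|\varphi(\xi)-\varphi(\xi')|\leq\varepsilon/4$ whenever $|\xi-\xi'|\leq q/s$. Define $\lambda_j$, for $-q\leq j\leq s+1$, by
$$\lambda_{-q}=1,\qquad\lambda_j=\lambda_{j-1}+\varphi(j/s).$$
The numbers $\lambda_j^{1/d}$ are nondecreasing, and consecutive ones differ by at most $1$. After a shift of indices, Theorem~\ref{samuel} gives a $d$-dimensional complete intersection $(S,M_S)$ of multiplicity $e$ and positive integers $a,h$ such that, with $c_0=eh^d/d!$,
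\begin{equation}\label{approx}
|L_S(a+jh)/c_0-\lambda_j|<1\qquad\text{for } -q\leq j\leq s+1.
\end{equation}
Put $n=sh$, $w=qh$, $c=qc_0$ and $N=a+n+1$. Choose $g\in M_S^N$, and let $R=S[u]/(u^w-g)$.

Let $0\leq i\leq n$ and $j=\lfloor i/h\rfloor$, so that $jh\leq i+1\leq(j+1)h$. By Lemma~\ref{average}, $H_R(a+i)=L_S(a+i+1)-L_S(a+i+1-qh)$. Since $L_S$ is nondecreasing, \eqref{approx} yields
$$\lambda_j-\lambda_{j+1-q}-2\ \leq\ \frac{H_R(a+i)}{c_0}\ \leq\ \lambda_{j+1}-\lambda_{j-q}+2.$$
The differences of $\lambda$'s on the left and right are sums of $q-1$ and $q+1$ values of $\varphi$, respectively. All these values are taken at points within $q/s$ of $i/n$. Dividing by $q$ and using $0\leq\varphi\leq1$, we obtain
$$\left|\frac{H_R(a+i)}{c}-\varphi\Big(\frac in\Big)\right|\ \leq\ \frac{q+1}{q}\cdot\frac{\varepsilon}{4}+\frac3q\ <\ \varepsilon.$$
This proves the main assertion for $d\geq1$. For $d=0$, take the ring constructed for $d=1$ and factor out a nonzerodivisor in $M^N$.

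For (1), choose $S=k[[\Gamma]]$ and $g=\tau^\gamma$, where $\gamma\geq e$ is prime to $w$ and so large that $\tau^\gamma\in M_S^N$. By Lemma~\ref{glue}, $R$ is a numerical semigroup ring of multiplicity $we=qhe=c$. For (2), apply Lemma~\ref{bertini} to $R$.
\end{proof}

In a one-dimensional Cohen-Macaulay ring the equality $\mu(M^i)=e$ persists for all larger $i$. The first corollary shows that this stabilization has no approximate version, even for complete intersections.

\begin{corollary}\label{dim one}
For every $\varepsilon>0$ and $m\geq1$ there are a complete intersection numerical semigroup ring $(R,M)$, of multiplicity $e$ say, and integers $i_1<j_1<\cdots<i_m<j_m$ such that, for $l=1,\ldots,m$,
$$\mu(M^{i_l})>(1-\varepsilon)e\qquad\text{and}\qquad\mu(M^{j_l})<\varepsilon e.$$
\end{corollary}

\begin{proof}
Let $\varphi$ be alternately $1$ and $0$ on $2m$ disjoint closed subintervals of $[0,1]$ of positive length. Apply Theorem~\ref{main}(1) with an error smaller than $\varepsilon$ and smaller than each of these lengths. Each subinterval then contains a point $i/n$.
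\end{proof}

\begin{corollary}\label{all dims}
Let $k$ be infinite, and let $d\geq2$, $m\geq1$ and $C>0$. There are a normal $d$-dimensional complete intersection $(R,M)$ over $k$ with an isolated singularity and integers $i_1<j_1<\cdots<i_m<j_m$ such that
$$\mu(M^{i_l})>C\,\mu(M^{j_{l'}})\qquad\text{for all } l,l'.$$
\end{corollary}

\begin{proof}
Use the same $\varphi$ in Theorem~\ref{main}(2), with an error that is also smaller than $1/(C+1)$.
\end{proof}

\begin{remarks}
(1) If the associated graded ring of a local ring has positive depth, then the Hilbert function is nondecreasing. So for $\varepsilon\leq 1/2$ and $C\geq1$, the rings in the two corollaries have associated graded rings of depth zero.

(2) The embedding dimension in Theorem~\ref{main} depends on $\varphi$ and $\varepsilon$, and the large drops are spread over many steps. We do not know whether the ratios $\mu(M^i)/\mu(M^j)$, $i<j$, are bounded over the one-dimensional complete intersections of a fixed embedding dimension.

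(3) By \cite{Put} and Example~\ref{explicit}, the least embedding dimension of a one-dimensional complete intersection whose Hilbert function decreases somewhere lies between $4$ and $11$. We have not determined it.
\end{remarks}

\end{document}
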